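\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{theo}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{cor}[defi]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\Q}{\mathcal Q}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}\Large\scshape large $s$-harmonic functions and the one-phase problem\\ in three dimensions, for every $s\in(0,1)$\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}\begin{minipage}{425pt}\small
\textbf{Abstract.} We prove that, for every $s\in(0,1)$, the homogeneous minimizers of the one-phase problem for $(-\Delta)^s$ in $\R^3$ are half-space solutions. Free boundaries of minimizers are therefore smooth in $\R^3$, and in $\R^n$ their singular set has dimension at most $n-4$. We also classify stable cones when $s\le7/8$, and for all $s$ when their positivity set is connected.

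The main tool is the large $s$-harmonic function whose singular trace on the free boundary equals one. Comparison with an explicit large subsolution turns stability into a bound on the total curvature of the free boundary.
\end{minipage}\end{center}

\tableofcontents

\section{Introduction}

This paper concerns the one-phase free boundary problem for the fractional Laplacian, introduced by Caffarelli, Roquejoffre and Sire \cite{CRS}. Fix $s\in(0,1)$ and $a=1-2s$. After the extension of \cite{CS}, one minimizes
\[
J(v,B)=\int_{B\cap\{y>0\}}y^a|\nabla v|^2\,dx\,dy+\Lambda\,\big|\{x:(x,0)\in B,\ v(x,0)>0\}\big|
\]
among functions $v(x,y)\ge0$ on $\R^n\times[0,\infty)$. Blow-ups of minimizers at free boundary points are \emph{minimizing cones}, that is, minimizers homogeneous of degree $s$. The size of the singular set is governed by the first dimension $k_s^*$ in which there is a nonzero minimizing cone other than a half-space solution.

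For the classical problem of Alt and Caffarelli \cite{AC}, minimizing cones are flat in $\R^3$ by Caffarelli, Jerison and Kenig \cite{CJK}, and in $\R^4$ by Jerison and Savin \cite{JS}. De Silva and Jerison \cite{DJ} found a singular one in $\R^7$, and the preprint \cite{OA} asserts that seven is the critical dimension.

Much less is known for $s<1$. Flat free boundaries are $C^{1,\alpha}$ \cite{DR,DSS} and in fact smooth: see \cite{DS2} for $s=1/2$, and Barrios, Ros-Oton and Weidner \cite{BRW} and Lyu \cite{Lyu} for all $s$. The bound $k_s^*\ge3$ is due to De Silva and Savin \cite{DS1} for $s=1/2$, and to Engelstein, Kauranen, Prats, Sakellaris and Sire \cite{EKPSS} in general. The work closest to ours is that of Fern\'andez-Real and Ros-Oton \cite{FR}. They computed the second variation, excluded axially symmetric stable cones for $n\le5$, and left the general classification open for $n\ge3$. For the related problem of stable nonlocal minimal cones in $\R^3$, see \cite{CCS,Ts}, where the order is close to an endpoint.

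We settle the case $n=3$ for minimizers, in the whole range $0<s<1$. The method comes from Abatangelo's theory of large $s$-harmonic functions \cite{Ab} (see also Grubb \cite{Gr}). These functions blow up like $\mathrm{dist}^{s-1}$ and have a singular boundary trace, which enters the integration by parts formula and the maximum principle. That they are the natural variations of the free boundary was observed in \cite{FR}. The use of the Gauss--Bonnet theorem on the spherical section goes back to \cite{CJK}.

\subsection{The notion of stable cone}

Let $n=3$ and $\Delta_a=\Delta+\frac ay\partial_y$. For $t+iy=re^{i\theta}$ put
\[
U_0(t,y)=\Big(\frac{r+t}2\Big)^s,\qquad \gamma_s=\frac{\pi s}{\sin\pi s},\qquad
c_s=\int_0^\pi\cos^{4s}\tfrac\theta2\,\sin^a\theta\,d\theta=2^a\gamma_s .
\]
The value of $\Lambda$ only fixes a multiplicative constant, and we take $\Lambda=s\,c_s$. The free boundary condition is then $U/U_0\to1$, where $t$ is the signed distance from $x$ to the free boundary (see the Appendix).

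\begin{defi}\label{def}
A \emph{regular cone} is a continuous function $U\ge0$ of locally finite energy, homogeneous of degree $s$, with the following properties. Write $u=U(\cdot,0)$.
\begin{itemize}
\item $\Delta_aU=0$ for $y>0$, and $y^aU_y=0$ on $\{u>0\}$.
\item $\Omega=\{u>0\}\cap S^2$ is a smooth open set with boundary $\Sigma\ne\varnothing$, and $U/U_0\to1$ at $\Sigma$.
\end{itemize}
It is \emph{flat} if $U=U_0(x\cdot e,y)$ for a unit vector $e$. It is \emph{stable} if $J$ has nonnegative second derivative at $\eps=0$ along all families $U\circ(\mathrm{id}+\eps\Phi)+\eps\varphi$. Here $\Phi$ is a horizontal vector field and $\varphi$ is a function. Both are smooth, even in $y$ and compactly supported away from the origin, and $\varphi$ is supported in $\{U>0\}$.
\end{defi}

\subsection{Hypotheses and main results}

We rely on two known results.
\begin{description}
\item[(R)] \cite{EKPSS,Lyu} One has $k_s^*\ge3$. Outside a closed singular set, the free boundary of a minimizer is a $C^\infty$ hypersurface with the positivity set on one side. The singular set is empty if $n<k_s^*$, and has Hausdorff dimension at most $n-k_s^*$ otherwise.
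\item[(S)] The Schauder theory in slit domains of \cite{DS2,JN}, stated in Paragraph \ref{sec:exp}.
\end{description}
By (R), every nonzero minimizing cone over $\R^3$ is a stable regular cone.

\begin{theo}\label{main}
For every $s\in(0,1)$, every nonzero minimizing cone over $\R^3$ is flat. Hence $k_s^*\ge4$.
\end{theo}

\begin{cor}
For every $s\in(0,1)$, free boundaries of minimizers are smooth if $n\le3$. If $n\ge4$, their singular set has Hausdorff dimension at most $n-4$.
\end{cor}

The corollary follows from the theorem and (R). The theorem follows from the next three statements, in which $\Omega'=S^2\setminus\overline\Omega$.

\begin{theo}[Connected positivity set]\label{conn}
Let $s\in(0,1)$. A stable regular cone with $\Omega$ connected is flat.
\end{theo}

\begin{theo}[Disconnected positivity set]\label{disc}
If a stable regular cone has $\Omega$ disconnected, then $s>7/8$ and $|\Omega'|<1.075$.
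\end{theo}

\begin{theo}[Density of the zero set]\label{dens}
If $s\ge7/8$, every nonzero minimizing cone over $\R^3$ satisfies $|\Omega|^2\le122\,|\Omega'|$.
\end{theo}

Indeed, if $|\Omega'|<1.075$, then $|\Omega|^2>132>122\,|\Omega'|$. So a minimizing cone has $\Omega$ connected, and Theorem \ref{conn} applies.

Theorems \ref{conn} and \ref{disc} also show that all stable regular cones are flat when $s\le7/8$. For $s>7/8$ we do not exclude stable cones that are disconnected and not minimizing.

Section \ref{sec:lin} develops the linear theory on the unit sphere and derives pointwise curvature inequalities. Sections \ref{sec:conn}, \ref{sec:disc} and \ref{sec:dens} prove the three theorems above. The second variation is computed in the Appendix.

\subsection*{Notations}
\begin{itemize}
\item $X=(x,y)$. The open upper unit hemisphere of $\R^4$ is $S$, with boundary $S^2$ and measure $dm=y^ad\mathcal H^3$.
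\item Integrals with no specified domain are over $S$ with respect to $dm$, and $\|\cdot\|$ is the norm of $L^2(dm)$.
\item $\nu$ is the inner conormal of $\Omega$. If $\xi$ is an arclength parametrization of $\Sigma$, then $\kappa$ is defined by $\nu'=\kappa\xi'$.
\item $\langle\cdot\rangle$ is the average over $(0,\pi)$ with weight $\cos^{4s}\frac\theta2\sin^a\theta$. Euler's Beta integral gives
\begin{equation}\label{mom}
\langle\cos\theta\rangle=s,\qquad\langle\tan^2\tfrac\theta2\rangle=\frac{1-s}s .
\end{equation}
\end{itemize}

\section{Linear theory on the hemisphere}\label{sec:lin}

Throughout, $U$ is a regular cone. Set
\[
L=-y^{-a}\mathrm{div}_S(y^a\nabla_S)+(1-s)(2-s),\qquad
\D(\varphi)=\int|\nabla_S\varphi|^2+(1-s)(2-s)\varphi^2 .
\]
If $v$ is homogeneous of degree $\lambda$, then $-\Delta_av=Lv-(\lambda+1-s)(\lambda+2-s)v$ on $S$. In particular $LU=2U$ and $L\partial_eU=0$ for $e\in\R^3$.

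For $O\subset S^2$ open, let $\W(O)$ be the $\D$-closure of the smooth even functions vanishing near $S^2\setminus O$. Let $\lambda_1(O)$ be the infimum of $\D(\varphi)/\|\varphi\|^2$ on $\W(O)$, and write $\W=\W(\Omega)$. Since $U$ is a positive eigenfunction, $\lambda_1(\Omega)=2$.

The metric $y^{-2}g_S$ makes $S$ a model of hyperbolic space $\mathbb H^3$ (compare \cite{CG}). Its volume is $dV=y^{-3}d\mathcal H^3$, and $y=1/\cosh\rho$, where $\rho$ is the distance to the north pole. One has
\begin{equation}\label{hyp}
\Delta_{\mathbb H}y^k=k(k-2)y^k-k(k+1)y^{k+2},\qquad
L(y^{s-1}\phi)=y^{s-3}(-\Delta_{\mathbb H}-1+s^2)\phi .
\end{equation}

\subsection{Expansions at the free boundary}\label{sec:exp}

Let $\Gamma$ be the cone over $\Sigma$. Extend $\nu$ and $\kappa$ to $\Gamma$ with degrees $0$ and $-1$. Near $\Gamma\setminus\{0\}$ write $X=(z+t\nu(z),y)$ with $z\in\Gamma$, and $t+iy=re^{i\theta}$. The volume element is $(1+\kappa t)\,dz\,dt\,dy$.

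We write $g=O_*(r^k)$ if $g$ is even in $y$, smooth off $\Gamma$, and $|\nabla^jg|\le C_jr^{k-j}$ for all $j$. We call $g$ \emph{expandable} if, for every $k$, it equals a polynomial in $(t,r)$ with smooth coefficients on $\Gamma$, up to $O_*(r^k)$. Result (S) is the following local statement.
\begin{quote}
Let $v$ be a weak solution of $\Delta_av=U_0g/r$, with $v=0$ on $\{y=0,\,t<0\}$ and $y^av_y=0$ on $\{y=0,\,t>0\}$. If $g$ is expandable, so is $v/U_0$.
\end{quote}
The bounds on the derivatives of the remainder follow from the bound on its size by rescaling. Indeed, away from $\Gamma$, solutions are smooth and even across the Neumann part, and equal $y^{2s}$ times a smooth even function across the Dirichlet part.

In the $(t,y)$-plane,
\[
\partial_tU_0=sU_0/r,\qquad \Delta_aU_0=0,\qquad \Delta_a(tU_0)=2sU_0/r,\qquad \Delta_a(rU_0)=2U_0/r .
\]
Hence, for a smooth function $\alpha$ on $\Gamma$,
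\begin{equation}\label{expU}
U=U_0\Big(1-\frac{s\kappa}2r+\alpha(t-sr)+O_*(r^2)\Big).
\end{equation}
Put $V=s\kappa-\frac{1-s^2}s\alpha$ and $U_0'=(\frac{r-t}2)^{1-s}$. Differentiating,
\begin{align}
U_t&=s\frac{U_0}r\Big(1+\frac\kappa2(sr-t)-Vr+O_*(r^2)\Big),\label{expt}\\
y^aU_y&=s2^a\frac{U_0'}r\Big(1-\frac\kappa2\big((1-s)r+t\big)+\frac s{1-s}(V-\kappa)r+O_*(r^2)\Big).\label{expy}
\end{align}
The derivatives of $U$ in $z$ are $U_0\,O_*(r)$.

\subsection{Large functions and integration by parts}

Let $\X$ be the space of smooth functions $\psi$ on $S$ such that $\psi$ is smooth and even across $\Omega$, $y^{-2s}\psi$ is smooth and even across $\Omega'$, and near $\Sigma$
\[
\psi=\frac{U_0}r\Big(E\psi\,\Big[1+\frac\kappa2(sr-t)\Big]+r\,\N\psi+O_*(r^{7/4})\Big),\qquad E\psi,\ \N\psi\in C^\infty(\Sigma).
\]
Thus $E\psi$ is the singular trace of \cite{Ab}, up to normalization.

For $\psi\in\X$ the terms of order $U_0r^{-3}$ and $U_0r^{-2}$ in $L\psi$ cancel, so $L\psi\in L^2(dm)$. If $E\psi=0$, then $\psi\in\W$. Green's formula on $\{r>\eps\}$ gives, as $\eps\to0$,
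\begin{equation}\label{green}
\int\psi L\chi-\chi L\psi=c_s\int_\Sigma E\psi\,\N\chi-E\chi\,\N\psi,\qquad\psi,\chi\in\X .
\end{equation}
By \eqref{expt},
\begin{equation}\label{jac}
\partial_eU\in\X,\qquad E\,\partial_eU=s\,\nu\cdot e,\qquad\N\partial_eU=-sV\,\nu\cdot e .
\end{equation}
For $\psi\in\X$ and $\varphi\in\W$ define
\[
\Q(\psi+\varphi)=\int\psi L\psi-c_s\int_\Sigma E\psi\,(\N\psi+VE\psi)+2\int\varphi L\psi+\D(\varphi).
\]
By \eqref{green}, this depends only on the sum $\psi+\varphi$. The next proposition is our version of the stability inequality of \cite{FR}. It is proved in the Appendix.

\begin{prop}\label{stab}
If $U$ is stable, then $\Q(\psi)+\frac14\|\psi\|^2\ge0$ for all $\psi\in\X+\W$.
\end{prop}

\subsection{An explicit large subsolution}

Let $\omega$ be the hyperbolic harmonic measure of $\Omega$, and set
\[
\omega(X)=\frac1\pi\int_\Omega\frac{y^2\,d\xi}{|X-\xi|^4},\qquad
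q=\frac{|\nabla_{\mathbb H}\omega|^2}{4\omega^2(1-\omega)^2},\qquad
A_0=\Big(\frac2y\Big)^{1-s}\omega^{\frac{1+s}2}(1-\omega)^{\frac{1-s}2}.
\]

\begin{prop}\label{sub}
We have $q\le1$, $A_0\in\X$, $EA_0=1$, $\N A_0=0$, and
\[
F:=-LA_0=(1-s^2)(1-q)\,y^{-2}A_0\ge0 .
\]
\end{prop}
\begin{proof}
The bound $q\le1$ is the Schwarz lemma for hyperbolic harmonic functions (see \cite{Bu}). By invariance it suffices to check it at the north pole. There $\omega=|\Omega|/4\pi$ and $|\nabla\omega|=\frac1{2\pi}|\int_\Omega\xi\,d\xi|$. For given area the latter is largest for a cap, where it equals $2\omega(1-\omega)$.

The function $\phi(\omega)=\omega^{\frac{1+s}2}(1-\omega)^{\frac{1-s}2}$ satisfies $4\omega^2(1-\omega)^2\phi''=-(1-s^2)\phi$. With \eqref{hyp} this gives the formula for $F$. The required behaviour across $\Omega$ and $\Omega'$ holds because $(1-\omega)/y^2$ and $\omega/y^2$, respectively, are smooth, even and positive there.

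Now let $X_0$ be at small distance $r$ from $\Gamma$, with foot point on the ray through $\xi_0\in\Sigma$. The osculating cap of $\Omega$ at $\xi_0$ is $D=\{\ell>0\}$, where
\[
\ell(x)=x\cdot\nu(\xi_0)+\kappa(\xi_0)(1-x\cdot\xi_0).
\]
With $R=\sqrt{\ell^2+y^2}$, its harmonic measure is $\omega_D=\frac12(1+\ell/R)$. So the function $A_0$ associated with $D$ is $U_0(\ell,y)/R$.

In $B_{r/2}(X_0)$ we have $\ell=t+\frac\kappa2r^2+O_*(r^3)$. Since $\partial_t\log(U_0/r)=(sr-t)/r^2$,
\[
\frac{U_0(\ell,y)}R=\frac{U_0}r\Big(1+\frac\kappa2(sr-t)+O_*(r^2)\Big).
\]
At distance $\sigma$ from $\xi_0$, the set $\Omega\triangle D$ has width $O(\sigma^3)$. Hence $(\omega-\omega_D)/y^2=O_*(r^{-1/4})$ in the same ball. Also $y^2/\omega_D=2R(R-\ell)$ and $y^2/(1-\omega_D)=2R(R+\ell)$. Therefore $\omega/\omega_D$ and $(1-\omega)/(1-\omega_D)$ are both $1+O_*(r^{7/4})$, which gives the expansion of $A_0$.
\end{proof}

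\subsection{The large harmonic function and the curvature}

Let $\psi_0=\chi\,U_t/s$, where $\chi$ is a cutoff equal to $1$ near $\Sigma$. Since $U_t=\nu\cdot\nabla_xU$ and $\nabla\nu$ is tangential, $rL\psi_0/U_0$ is expandable. Solve $L\varphi=-L\psi_0$ in $\W$. By (S), the function $A=\psi_0+\varphi$ satisfies
\[
A\in\X,\qquad LA=0,\qquad EA=1 .
\]
Set $b=\N A$ and $H=V+b$. We have $A-A_0\in\W$ and $L(A-A_0)=F\ge0$. The maximum principle and \eqref{green} give
\begin{equation}\label{Ab}
A\ge A_0,\qquad b\ge0,\qquad c_s\int_\Sigma b=\int FA,\qquad\Q(A)=-c_s\int_\Sigma H .
\end{equation}

\begin{prop}\label{curv}
On $\Sigma$ we have $H\ge0$, $V\ge\kappa$ and $V\ge s\kappa$. Moreover $\int_\Sigma H\nu=0$.
\end{prop}
\begin{proof}
\emph{Step 1: the claims on $H$.} Let $|e|=1$. The function $(1+\eps)A-\partial_eU/s$ is annihilated by $L$ and has positive trace. Its negative part lies in $\W$, so it vanishes. Thus $A-\partial_eU/s\ge0$. If $e=\nu(\xi_0)$, the trace of this function vanishes at $\xi_0$. Its coefficient $\N$ at $\xi_0$, which is $H(\xi_0)$, is therefore nonnegative. Applying \eqref{green} to $A$ and $\partial_eU$ gives $\int_\Sigma H\nu=0$.

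\emph{Step 2: $V\ge\kappa$.} The conjugate function $y^aU_y$ solves $\Delta_{-a}(y^aU_y)=0$ and has degree $(1-s)-1$. Consider the space $\X$ and the operator $L$ with $(s,\Omega,t,\kappa)$ replaced by $(1-s,\Omega',-t,-\kappa)$. By \eqref{expy}, the function $y^aU_y/(s2^a)$ lies in this space, is annihilated by this operator, and has trace $1$. So it is the function $A$ of the pair $(1-s,\Omega')$. The construction of $A$ and the inequality $b\ge0$ hold for any smooth open set and any order. By \eqref{expy}, here $b=\frac s{1-s}(V-\kappa)$.

\emph{Step 3: $V\ge s\kappa$.} We must show that $\alpha(\xi_0)\le0$. Use Cartesian coordinates $\bar X=(\bar z,\bar t,y)$ centred at $\xi_0$, with $\bar t$ along $\nu(\xi_0)$. Let
\[
P=U_0(\bar t,y)(\bar t-s\bar r),\qquad\Xi=P\min\{R^{-5},|\bar X|^{-5}\},\qquad R>0 .
\]
Both $P$ and its Kelvin transform $|\bar X|^{-5}P$ are annihilated by $\Delta_a$. On $\{y=0\}$ we have $\Xi\ge0$, $y^a\Xi_y\le0$ and $y^aU_y\ge0$. Integrate the absolutely convergent integral $\int_{\{y>0\}}y^a\nabla U\cdot\nabla\Xi$ by parts in both ways. This gives
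\[
5R^{-6}\int_{\{|\bar X|=R,\ y>0\}}y^aUP=\int_{\{y=0\}}\big(U\,y^a\Xi_y-\Xi\,y^aU_y\big)\le0 .
\]
Near $\xi_0$ we have $t=\bar t+Q(\bar z)+O(|\bar X|^3)$ for a quadratic form $Q$. By \eqref{expU}, as $R\to0$,
\[
R^{-1-s}\big(U(\xi_0+R\bar X)-R^sU_0\big)\longrightarrow U_0\Big(\frac{sQ(\bar z)}{\bar r}-\frac{s\kappa}2\bar r\Big)+\alpha P
\]
on the unit hemisphere, with domination by $C\bar r^{\,s-1}$. By \eqref{mom}, $P$ is orthogonal, with weight $y^a$, to $U_0$ times any function independent of the angle $\bar\theta$. Hence $\alpha(\xi_0)\|P\|^2\le0$.
\end{proof}

\subsection{A Faber--Krahn estimate}

\begin{lem}\label{FK}
Let $O\subset S^2$ be open with $|O|=2\pi(1-\eta)$, $\eta>0$. Then $\lambda_1(O)>2$. If $s\ge7/8$, then
\[
\lambda_1(O)\ge2+2.6\,s\min\{\eta,0.18\}.
\]
\end{lem}
\begin{proof}
Cap symmetrization on each sphere $\{y=\mathrm{const}\}$ does not increase the Rayleigh quotient \cite{Ba}. So we may assume $O=\{x_3>\eta\}$. Let $\delta=\min\{\eta,0.18\}$ and $\ell=\sqrt{1+\delta^2}\,x_3-\delta$, so that $O\subset\{\ell>0\}$.

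Write $\ell=y\sinh\tau$, $R=y\cosh\tau$ and $\Phi=U_0(\ell,y)=(ye^\tau/2)^s$. The function $\tau$ is the signed distance to a hyperbolic plane. Hence, in the hyperbolic metric,
\[
|\nabla\tau|=1,\qquad\Delta_{\mathbb H}\tau=2\tanh\tau,\qquad\nabla y\cdot\nabla\tau=-y\big(\tanh\tau+\delta y^2/R\big).
\]
With \eqref{hyp} these give
\[
L\Phi=\Big(2+\frac{2s\delta}R\Big)\Phi,\qquad L(R\Phi)=\Big(6R-\frac2R+4\delta(s+\tanh\tau)\Big)\Phi .
\]
Testing the first identity with the first eigenfunction of $\{\ell>0\}$ proves $\lambda_1(O)>2$.

For $s\ge7/8$ let $\Phi_1=(1+\frac{s\delta}2R)\Phi$. Then
\[
(L-2-2.6s\delta)\Phi_1\ge s\delta\Big(\frac1R+(2-1.3\delta)R-\frac\delta4-2.6\Big)\Phi\ge0,
\]
because $2\sqrt{2-1.3\delta}>2.65>2.6+\delta/4$. Testing again gives the second claim.
\end{proof}

\section{Connected positivity set: proof of Theorem \ref{conn}}\label{sec:conn}

By Lemma \ref{FK}, $\delta:=|\Omega|-2\pi\ge0$. Since $\Omega$ is connected, its Euler characteristic satisfies $\chi(\Omega)\le1$. The Gauss--Bonnet theorem gives
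\begin{equation}\label{GB}
\int_\Sigma\kappa=|\Omega|-2\pi\chi(\Omega)\ge\delta .
\end{equation}
Our aim is to prove that $\int_\Sigma|\kappa|<2\pi$.

\subsection{The test function}

Let $h=A_0/A\in(0,1]$. It is smooth and even off $\Sigma$, and $h=1+O_*(r)$. It satisfies
\[
y^{-a}\mathrm{div}_S(y^aA^2\nabla_Sh)=FA .
\]
Let $\zeta\in C^1[0,1]$ with $\zeta(1)=0$. Then $A\zeta(h)\in\W$. Multiply the equation by $\int_h^1\zeta'^2$ and integrate by parts. The boundary terms on $\{r=\eps\}$ are $O(\eps)$, so
\begin{equation}\label{flux}
\D\big(A\zeta(h)\big)=\int A^2\zeta'(h)^2|\nabla_Sh|^2=\int FA\Big(\int_h^1\zeta'^2\Big).
\end{equation}

We apply Proposition \ref{stab} to $\frac12A\sqrt{3+h^2}=A+A\zeta(h)$. Here $\zeta'(h)^2\le h^2/12$, so \eqref{Ab} and \eqref{flux} give
\[
c_s\int_\Sigma H\le\frac1{36}\int FA+\frac3{16}\|A\|^2+\frac1{16}\|A_0\|^2 .
\]
Next, $1\le\frac{49}{45}h^2+(1-h^4)^2$, because $2z-z^3\le\frac43\sqrt{2/3}<\frac{49}{45}$ on $[0,1]$. Using $\lambda_1(\Omega)=2$ and \eqref{flux} with $\zeta=1-h^4$, we get
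\[
\|A\|^2\le\frac{49}{45}\|A_0\|^2+\frac87\int FA\,(1-h^7).
\]
Finally let $\eps=\frac23(1-s^2)$. Since $1\le q+(1-q)\eps y^{-2}+(1-\eps y^{-2})_+$,
\[
\|A_0\|^2\le c_s(N_1+N_2)+\frac23\int FA\,h,
\]
where
\[
N_1=\frac1{c_s}\int qA_0^2,\qquad N_2=\frac1{c_s}\int(1-\eps y^{-2})_+A_0^2 .
\]

In the combination of these three inequalities, the coefficient of $FA$ is
\[
\frac1{36}+\frac3{14}(1-h^7)+\frac8{45}h .
\]
It is maximal when $h^6=16/135$, and there $h<0.705$. So it is at most $\frac1{36}+\frac3{14}+\frac{16}{105}\cdot0.705<0.35$. By \eqref{Ab},
\begin{equation}\label{key}
\int_\Sigma(H-0.35\,b)\le\frac4{15}(N_1+N_2).
\end{equation}

\subsection{Estimates for the subsolution}

At the north pole $\omega$ takes the value $\mu=|\Omega|/4\pi=\frac12+\frac\delta{4\pi}$. We also have
\[
c_s^{-1}A_0^2\,dm=2\gamma_s^{-1}\,\omega^{1+s}(1-\omega)^{1-s}y^2\,dV .
\]

\begin{lem}
$N_1\le2\pi+4.91(1-s)+\delta$.
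\end{lem}
\begin{proof}
Let $\Psi\ge0$ solve $-\Psi''=\omega^{s-1}(1-\omega)^{-1-s}$ with $\Psi(0)=\Psi(1)=0$. Explicitly, $s\Psi'=\gamma_s-(\frac\omega{1-\omega})^s$. Then
\[
N_1=\frac1{2\gamma_s}\int_{\mathbb H^3}\big(-\Delta_{\mathbb H}\Psi(\omega)\big)\,y^2\,dV .
\]
The Green function of $\mathbb H^3$ with pole at the north pole is $G=\frac1{4\pi}(\coth\rho-1)$, and $y^2=1-\tanh^2\rho\le8\pi G$. Since $\Psi(\omega)$ is nonnegative and superharmonic, the Riesz decomposition gives $N_1\le4\pi\Psi(\mu)/\gamma_s$.

We use the elementary bounds $\pi s(1-s)\le\sin\pi s\le4s(1-s)$. The first gives $\Psi'(\frac12)=(\gamma_s-1)/s\le\gamma_s$. By concavity, $N_1\le4\pi\Psi(\frac12)/\gamma_s+\delta$. Moreover
\[
2\Psi(\tfrac12)=\int_0^1\frac{x^s+x^{-s}}{1+x}\,dx=\gamma_s+\int_0^1\frac{x^{1+s}+x^{1-s}}{(1+x)^2}\,dx\le\gamma_s+2-2\log2,
\]
because $x^{1+s}+x^{1-s}\le1+x^2$. We conclude using $1/\gamma_s\le\frac4\pi(1-s)$ and $16(1-\log2)<4.91$.
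\end{proof}

\begin{lem}
$N_2\le\frac{2\pi}{15}(1+2s)+\frac\delta5$.
\end{lem}
\begin{proof}
We have $\omega^s(1-\omega)^{1-s}\le\max\{s,1-s\}$ and $1/\gamma_s\le\min\{1,\frac{1-s}s\}$. The product of these two bounds is $1-s$. By the mean value property of $\omega$,
\[
N_2\le2\mu(1-s)\int_{\mathbb H^3}(y^2-\eps)_+\,dV .
\]
With $T^2=1-\eps$ and $\tau=\tanh\rho$, the last integral equals
\[
4\pi\int_0^T\frac{(T^2-\tau^2)\tau^2}{(1-\tau^2)^2}\,d\tau=4\pi\sum_{k\ge1}\frac{2k\,T^{2k+3}}{(2k+1)(2k+3)}\le\frac{8\pi}{15}\frac{T^5}\eps .
\]
Now $T^2=\frac{1+2s^2}3$ is at most $\frac{1+s}2$ and at most $\frac{1+2s}3$. Hence $T^5\le\frac{1+s}2\cdot\frac{1+2s}3$, and $N_2\le2\mu\cdot\frac{2\pi}{15}(1+2s)$. This gives the claim.
\end{proof}

\subsection{Conclusion}

By Proposition \ref{curv}, $H\ge\kappa_+$ and $V\ge\kappa_+-s\kappa_-$. Therefore
\[
H-0.35\,b=0.65H+0.35V\ge\kappa_+-0.35s\,\kappa_-=\frac{1-0.35s}2|\kappa|+\frac{1+0.35s}2\kappa .
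\]
Combining this with \eqref{GB}, \eqref{key} and the two lemmas,
\[
\frac{1-0.35s}2\int_\Sigma|\kappa|+\frac\delta2\le3.1-1.085s+0.32\,\delta .
\]
Since $3.1-1.085s=3.1\,(1-0.35s)$, we obtain $\int_\Sigma|\kappa|\le6.2<2\pi$.

By \eqref{GB} this forces $\chi(\Omega)=1$, so $\Sigma$ is a single closed curve. Its conormal $\nu$ traces a closed spherical curve of length $\int_\Sigma|\kappa|<2\pi$. Such a curve lies in an open hemisphere \cite{Ho}. Since $H\ge0$ and $\int_\Sigma H\nu=0$, it follows that $H\equiv0$.

Then $\kappa\le0$, and \eqref{GB} gives $\kappa\equiv0$. So $\Omega$ is a hemisphere. The first eigenvalue is simple, hence $U$ is flat.\qed

\section{Disconnected positivity set: proof of Theorem \ref{disc}}\label{sec:disc}

\subsection{Translating the two parts separately}

Write $\Omega=\Omega_1\cup\Omega_2$, with nonempty open parts having disjoint closures. Let $u_j$ be the restriction of $u$ to the cone over $\Omega_j$. Let $U_j\ge0$ be its Poisson extension for $\Delta_a$, and $Y_j=y^a\partial_yU_j|_{y=0}$.

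Away from the support of $u_j$, the function $y^{-2s}U_j$ is smooth and even, and $Y_j$ is a positive multiple of $u_j*|x|^{-3-2s}$. Also $Y_1+Y_2=0$ on $\Omega$.

To integrate along rays, put $v=\varrho^{1/2}-\varrho^{-1/2}$, so that $|x-\varrho\xi|^2=\varrho(v^2+d^2)$ with $d=|x-\xi|$. The two radial integrals that arise are
\[
\int_\R\frac{(1+v^2)\,dv}{(v^2+d^2)^{3/2+s}},\qquad(3+2s)(2+2s)\int_\R\frac{dv}{(v^2+d^2)^{5/2+s}} .
\]
Evaluating them, we find for $x\in S^2\setminus\overline\Omega_j$, with one constant $C>0$,
\[
Y_j=C\int_{S^2}\Big(1+\frac{d^2}{2s}\Big)\frac{u_j(\xi)}{d^{2+2s}}\,d\xi,\qquad
\Delta_xY_j=4(1+s)^2C\int_{S^2}\frac{u_j(\xi)}{d^{4+2s}}\,d\xi .
\]
Both kernels are symmetric. Since $d\le2$,
\begin{equation}\label{ker}
\Delta_xY_j+sY_j\ge\sigma_sY_j,\qquad\sigma_s=s+\frac{s(1+s)^2}{2+s}.
\end{equation}
Let $I=\int_{S^2}u_1Y_2=\int_{S^2}u_2Y_1>0$. For $w=\alpha_1U_1+\alpha_2U_2$ with $\alpha_1,\alpha_2\in\R$, set
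\[
\J=\D(w)-2\|w\|^2=-\int_{S^2}w\,y^aw_y=(\alpha_1-\alpha_2)^2I .
\]

\begin{lem}
We have
\begin{equation}\label{cross}
4\sigma_s\J\le\|\nabla_xw\|^2\le\J+3s\|w\|^2 .
\end{equation}
\end{lem}
\begin{proof}
Near $\overline\Omega_1$ we have $w=\alpha_1U+(\alpha_2-\alpha_1)U_2$, and symmetrically near $\overline\Omega_2$. So $\partial_iw=\psi+\varphi$, where $\psi=\eta\,\partial_iU$, the smooth even function $\eta$ equals $\alpha_j$ near $\overline\Omega_j$, and $\varphi\in\W$ vanishes on $S^2$.

By \eqref{jac}, $\N\psi=-VE\psi$. Also $L(\psi+\varphi)=0$. Green's formula then gives
\[
\Q(\partial_iw)=-\int_\Omega\partial_iw\;\partial_i(y^aw_y).
\]
Since $u_1$ and $Y_2$ have degrees $s$ and $-s$, integration by parts on $S^2$ gives
\[
\int_{S^2}\nabla_xu_1\cdot\nabla_xY_2=-\int_{S^2}u_1(\Delta_xY_2+sY_2).
\]
This quantity is symmetric in the indices $1,2$, and by \eqref{ker} it is at most $-\sigma_sI$. Hence $\sum_i\Q(\partial_iw)\le-\sigma_s\J$. The first inequality follows from Proposition \ref{stab}.

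The second holds because the full gradient in $\R^4$ satisfies $\|\nabla w\|^2=\J+3s\|w\|^2$.
\end{proof}

\subsection{The case $s\le1/2$}

Let $\phi$ be a spherical harmonic of degree $k$ on $S^2$, normalized in $L^2(S^2)$. Let $\phi^\lambda$ be the extension of $|x|^\lambda\phi$. The formula for the fractional Laplacian of homogeneous functions (see \cite{DKK}) says that $-y^a\partial_y\phi^\lambda=p_k(\lambda)\phi$ on $S^2$, where
\begin{equation}\label{mult}
p_k(\lambda)=\frac{2\Gamma(1-s)}{\Gamma(s)}\,
\frac{\Gamma(\frac{k+3+\lambda}2)\,\Gamma(\frac{k+2s-\lambda}2)}{\Gamma(\frac{k+3+\lambda-2s}2)\,\Gamma(\frac{k-\lambda}2)} .
\end{equation}
Green's formula gives $p_k'(\lambda)=-(2\lambda+3-2s)\|\phi^\lambda\|^2$. Taking the logarithmic derivative of \eqref{mult},
\[
\|\phi^{s-1}\|^2=p_k(s-1)\sum_{j\ge0}\frac{(-1)^j\,2s}{(k+1+j)^2-s^2}\le\frac{2s\,p_k(s-1)}{(k+1)^2-s^2}.
\]

Let $k\ge1$. On $S^2$, the field $\nabla_x(|x|^s\phi)$ is the sum of two fields whose components are spherical harmonics of degrees $k-1$ and $k+1$. Their squared norms are $\frac{k(k+1+s)^2}{2k+1}$ and $\frac{(k+1)(k-s)^2}{2k+1}$. By \eqref{mult},
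\[
\frac{p_{k-1}(s-1)}{p_k(s)}=\frac{k+1-s}{k+1+s},\qquad\frac{p_{k+1}(s-1)}{p_k(s)}=\frac{k+s}{k-s}.
\]
Consequently, for $s\le1/2$,
\[
\frac{\|\nabla_x\phi^s\|^2}{p_k(s)}\le\frac{2s}{2k+1}\Big(k\,\frac{(k+1)^2-s^2}{k^2-s^2}+(k+1)\frac{k^2-s^2}{(k+2)^2-s^2}\Big)\le2s\Big(\frac53+\frac23\Big).
\]

Choose $\alpha_1>0>\alpha_2$ with $\int_{S^2}w=0$. By rotation invariance, both $\J$ and $\|\nabla_xw\|^2$ are diagonal in spherical harmonics. So $\|\nabla_xw\|^2\le\frac{14}3s\J$. This contradicts \eqref{cross}, because $4\sigma_s\ge6s$ and $\J>0$.

\subsection{The case $1/2<s\le7/8$}

The Neumann eigenvalues of $L-2$ on $S$ are $(k-s)(k+3-s)$, $k=0,1,2,\dots$ The eigenfunctions are the homogeneous polynomials of degree $k$ that are even in $y$ and annihilated by $\Delta_a$.

Choose $\alpha_1>0>\alpha_2$ with $\int w=0$. Then $\J\ge(1-s)(4-s)\|w\|^2$, and \eqref{cross} gives
\[
(1-s)(4-s)\,g(s)\le3,\qquad g(s)=\frac{4\sigma_s-1}s=4+\frac{4(1+s)^2}{2+s}-\frac1s .
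\]
On $[\frac12,1)$ we have $g\ge5.6$ and $g'\le8$. So the left-hand side is decreasing there. At $s=7/8$ it exceeds $\frac{25}{64}\cdot7.74>3$, a contradiction.

\subsection{The case $s>7/8$}

Let $n_j=\|U_j\|^2$, $\alpha_1=1/n_1$ and $\alpha_2=-1/n_2$. Since $U_1U_2\ge0$, we have $\|w\|^2\le1/n_1+1/n_2$. Also $4\sigma_s-1>6.77$. Then \eqref{cross} yields
\[
\frac I{n_1}+\frac I{n_2}\le\frac{3s}{6.77}<0.444\,s .
\]
Now $U_j\in\W(\Omega_j)$ and $\D(U_j)=2n_j+I$, so $\lambda_1(\Omega_j)\le2+I/n_j$.

Write $|\Omega_j|=2\pi(1-\eta_j)$. Since $2.6\cdot0.18>0.444$, Lemma \ref{FK} gives $2.6\,s\,\eta_j\le I/n_j$. This is trivial if $\eta_j\le0$. Hence
\[
|\Omega'|=2\pi(\eta_1+\eta_2)\le2\pi\cdot\frac{0.444}{2.6}<1.075 .\qed
\]

\section{Density of the zero set: proof of Theorem \ref{dens}}\label{sec:dens}

We use two competitors, quantitative versions of those in the density estimates of \cite{AC}. Let $\beta_k$ be the norm of the projection of $U$ on the $k$-th Neumann eigenspace of $S$. Let $Y=y^aU_y|_{y=0}$.

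\subsection{Filling the zero set}

Since $\D(U)=2\|U\|^2$,
\begin{equation}\label{constr}
\sum_{k\ge0}(k-s)(k+3-s)\beta_k^2=0 .
\end{equation}
In $B_1$ the Dirichlet energy of $U$ is $s\sum\beta_k^2$, and that of its $\Delta_a$-harmonic replacement is $\sum k\beta_k^2$. Minimality and \eqref{constr} give
\[
\frac\Lambda3|\Omega'|\ge\sum(s-k)\beta_k^2=\sum\frac{(k-s)(k-2)}{5-s}\beta_k^2\ge\frac{2s\beta_0^2-(1-s)\beta_1^2}{5-s}.
\]

We next bound $\beta_1$. Let $N=5-2s\le13/4$, and let $e$ be a unit vector. The averages of $(x\cdot e)^2$ and $(x\cdot e)^4$ on $(S,dm)$ are $\frac1N$ and $\frac3{N(N+2)}$. The function $(x\cdot e)^2-\frac1N$ is an eigenfunction with $k=2$. Since $U\ge0$, we have $(\int U\,x\cdot e)^2\le\int U\int U(x\cdot e)^2$. Therefore
\[
\beta_1^2\le\beta_0^2+\beta_0\beta_2\sqrt{\frac{2(N-1)}{N+2}} .
\]
The square root is at most $\sqrt{6/7}$, and \eqref{constr} gives $\beta_2^2\le\frac12\beta_0^2$. So $\beta_1^2\le\frac53\beta_0^2$, and
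\begin{equation}\label{fill}
\Lambda|\Omega'|\ge\frac{11s-5}{5-s}\,\beta_0^2 .
\end{equation}

\subsection{Cutting near the vertex}

For $\lambda>0$ let $\psi=\lambda(|X|^{2s-3}-1)_+$, which is $\Delta_a$-harmonic in $B_1\setminus\{0\}$. We compare $U$ with $U-v$, where $v=\min\{U,\psi\}$. In the next two sentences, integrals are over $\{y>0\}$.

We have $\int y^a\nabla U\cdot\nabla v=0$, since $v$ vanishes where $U$ does, and $\int y^a\nabla\psi\cdot\nabla v=0$, since $v$ vanishes on $\partial B_1$ and at the origin. Also $|\nabla v|^2=\nabla\psi\cdot\nabla v-\nabla U\cdot\nabla(\psi-U)_+$, so the Dirichlet energy increases by $\int y^a|\nabla v|^2=\int_{\R^3}Y\psi$.

Using $\int_{S^2}Y=s(3-s)\int U$, minimality gives
\[
\Lambda\,|\{0<u\le\psi\}|\le\int_{\R^3}Y\psi=\lambda(3-2s)\int U .
\]
The ray through $\xi\in\Omega$ meets this set in a segment of length $z^{1/3}$, where
\[
u(\xi)=\lambda\big(z^{s/3-1}-z^{-s/3}\big).
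\]
The right-hand side is convex and decreasing on $(0,1]$, so $z$ is a convex function of $u(\xi)$.

Let $\bar u$ be the mean of $u$ on $\Omega$, and choose $\lambda=\bar u/(2^{3-s}-2^s)$. Then $z=1/8$ corresponds to $\bar u$, and Jensen's inequality gives $|\{0<u\le\psi\}|\ge|\Omega|/24$. Moreover $2^{3-s}-2^s\ge2(3-2s)$, because $\sinh x/x$ is increasing and equality holds at $s=1$. Therefore
\begin{equation}\label{cut}
\Lambda|\Omega|^2\le12\int_{S^2}u\int U .
\end{equation}

\subsection{Conclusion}

By \eqref{mult},
\[
\int_{S^2}Y=-p_0(s)\int_{S^2}u=2s\,4^{-s}\,\frac{1+s}{1-s}\int_{S^2}u .
\]
Also $(\int U)^2=m(S)\beta_0^2$. Using $\sqrt{1-x}\le1-x/2$,
\[
m(S)=2\pi\int_0^1x^{-s}\sqrt{1-x}\,dx\le\frac{\pi(3-s)}{(1-s)(2-s)} .
\]
Hence
\[
\int_{S^2}u\int U\le4\pi\vartheta(s)\,\beta_0^2,\qquad\vartheta(s)=\frac{4^{s-1}(3-s)^2}{2(1+s)(2-s)} .
\]
With \eqref{fill} and \eqref{cut},
\[
|\Omega|^2\le48\pi\,\vartheta(s)\,\frac{5-s}{11s-5}\,|\Omega'| .
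\]
On $[\frac78,1)$ the logarithmic derivative of $\vartheta$ is less than $1$, and that of $\frac{5-s}{11s-5}$ is less than $-2$. So the constant is largest at $s=7/8$. There it is at most $48\pi\cdot0.901\cdot\frac{33}{37}<122$.\qed

\appendix
\section{Proof of Proposition \ref{stab}}

\emph{Step 1: the second variation.} Let $f$ be smooth, even in $y$ and compactly supported in a tubular neighbourhood of $\Gamma\setminus\{0\}$. Assume that $f$ depends only on $z$ for small $r$. With $\varphi$ as in Definition \ref{def}, put
\[
U_\eps=U(z,t+\eps f,y)+\eps\varphi,\qquad\Psi=fU_t+\varphi .
\]
We claim that
\begin{equation}\label{second}
\frac12\frac{d^2}{d\eps^2}\Big|_{\eps=0}J(U_\eps)=-\int_{\{y>0\}}y^a\Psi\Delta_a\Psi .
\end{equation}
Split the Dirichlet energy along the boundary of the tube $T=\{r<\delta\}$, and set $G=U_t^2+U_y^2$.

Outside $T$, integration by parts shows that half of the second derivative is
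\[
-\int_{T^c}y^a\Psi\Delta_a\Psi-\int_{\partial T}y^af^2\,(U_t\,\partial_rU_t+U_rU_{tt}).
\]
Inside $T$, the derivatives in $z$ contribute $O(\delta)$. For the rest, we shift the variable $t$ and differentiate, obtaining
\[
\frac12\int_\Gamma f^2\int_0^\pi\big((1+\kappa t)G_t-\kappa G\big)\,y^a\,r\cos\theta\,d\theta\,dz .
\]
Note that $\frac12G_t\cos\theta-U_rU_{tt}=U_y\,\partial_\theta U_t/r$. So the terms on $\partial T$ add up to $\int_\Gamma f^2(K_1+K_2)$, where
\[
K_1=\int_0^\pi(U_y\,\partial_\theta U_t-rU_t\,\partial_rU_t)(1+\kappa t)\,y^a\,d\theta,\qquad
K_2=-\frac\kappa2\int_0^\pi G\,y^a\,r\cos\theta\,d\theta .
\]

By \eqref{expt} and \eqref{expy},
\[
U_t=s\frac{U_0}r\Big(1-\frac\kappa2t+jr+O_*(r^2)\Big),\qquad
U_y=s\frac{U_0}r\tan\frac\theta2\,\Big(1-\frac\kappa2t+j'r+O_*(r^2)\Big),
\]
with coefficients satisfying $sj+(1-s)j'=-\kappa/2$. Using \eqref{mom},
\begin{align*}
K_1&=s^2c_s\Big\langle\frac{1-s-s\tan^2\frac\theta2}r+\frac\kappa2+(1-2s)j-s(j+j')\tan^2\frac\theta2\Big\rangle+O(r)=s^2c_s\kappa+O(r),\\
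K_2&=-\frac\kappa2s^2c_s\Big\langle1-\tan^2\frac\theta2\Big\rangle+O(r)=-\frac{s(2s-1)}2c_s\kappa+O(r).
\end{align*}
Thus $K_1+K_2\to\frac12s\,c_s\kappa$ as $\delta\to0$.

The measure of the positivity set changes by $\eps\int_\Gamma f-\frac{\eps^2}2\int_\Gamma\kappa f^2$. Since $\Lambda=s\,c_s$, the curvature terms cancel and \eqref{second} follows.

The same splitting gives the first derivative of the Dirichlet energy:
\[
s^2c_s\Big(\Big\langle1-\tan^2\frac\theta2\Big\rangle-2\Big)\int_\Gamma f=-s\,c_s\int_\Gamma f .
\]
This confirms the normalization of $\Lambda$.

\emph{Step 2: reduction to the hemisphere.} With $\Psi_1=fU_t$, the right-hand side of \eqref{second} equals
\[
\int_{\{y>0\}}y^a\big(-\Psi_1\Delta_a\Psi_1-2\varphi\Delta_a\Psi_1+|\nabla\varphi|^2\big).
\]
By density, stability makes this nonnegative for all $\varphi$ of finite energy that vanish on $\{U=0\}$ and have compact support away from the origin.

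Take $\psi=g\psi_0+\varphi_0$ on $S$. Here $g\in C^\infty(\Sigma)$ is extended to be independent of $(t,y)$, and $\varphi_0$ is smooth, even and zero near $\overline{\Omega'}$. Then $\N\psi=-VE\psi$, so $\Q(\psi)=\int\psi L\psi$. For $\zeta\in C_c^\infty(\R)$ let
\[
\Psi(X)=\zeta(\log|X|)\,|X|^{s-3/2}\,\psi(X/|X|).
\]
Near $\Gamma$ we have $|X|=|z|+O_*(r^2)$. So $\Psi=fU_t+\varphi$, with $f$ as in Step 1 and $\varphi=U_0\,O_*(r)$ near $\Gamma$. Integration by parts produces no term on $\Gamma$, and therefore
\[
0\le-\int_{\{y>0\}}y^a\Psi\Delta_a\Psi=\Big(\Q(\psi)+\frac14\|\psi\|^2\Big)\int_\R\zeta^2+\|\psi\|^2\int_\R\zeta'^2 .
\]
Dilating $\zeta$ gives $\Q(\psi)+\frac14\|\psi\|^2\ge0$. Every element of $\X+\W$ has the form $g\psi_0+\varphi_0$ with $\varphi_0\in\W$, so the proposition follows by density.\qed

\end{document}
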